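\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\half}{\lfloor d/2\rfloor}

\title{The Exponent of Idempotent Orthogonal Range Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the query bound of linear-space orthogonal range searching over idempotent semigroups, up to a factor $(\log n)^{o(1)}$, in every fixed dimension. It was known to lie between Afshani's lower bound $\Omega((\log n\log\log n)^{d-1})$ and the bound $O(\log^{2d-2}n)$ of range trees. Afshani conjectured that the former is almost tight, and asked whether idempotence leads to better data structures.

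We show that the exponent of $\log n$ is $1$ in the plane and $\lfloor 3d/2\rfloor-1$ for $d\ge3$. Thus idempotence improves on range trees for all point sets in every dimension $d\ge 2$, and the conjecture is true in the plane and false in all higher dimensions. The lower bound holds already for dominance queries, and its point set is built from tensor powers of Reed--Solomon codes. We also obtain the optimal logarithmic exponent in the second selection theorem for boxes.
\end{abstract}

\section{Introduction}

In semigroup orthogonal range searching, $n$ points in $\R^d$ carry weights from a commutative semigroup. We store some sums of weights, and we must express the total weight in any axis-parallel box through few of them. Many semigroups of interest, such as maximum, union and logical or, are \emph{idempotent}: $x+x=x$. For these, the sums that answer a query may overlap. This paper settles how much that freedom is worth when space is linear.

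\subsection{The Previous Results}

Yao~\cite{Yao} showed that the one-dimensional problem is governed by the inverse Ackermann function. In higher dimensions, range trees~\cite{Bentley} give linear space and query bound $O(\log^{2d-2}n)$. They use disjoint sums, and no better bound was known for idempotent semigroups.

Chazelle~\cite{Chazelle} proved that space $m$ forces a query bound of $\Omega((\log n/\log(2m/n))^{d-1})$. Afshani~\cite{Afshani} proved that the product of storage and query bound is $\Omega(n(\log n\log\log n)^{d-1})$. Both bounds allow overlaps, and both use uniformly spread points.

\paragraph{Idempotence and uniform point sets.}
Afshani also matched his bound for uniformly spread points and $(2d-1)$-sided queries, by letting one sum serve many levels of a range tree. He conjectured that such point sets are the hardest, so that his bound would be almost tight. His first open problem asks whether idempotence helps for arbitrary point sets. For other ranges, the role of idempotence was studied by Arya, Malamatos and Mount~\cite{AMM}.

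\subsection{Our Results}

Let $Q_d(n,m)$ be the best query bound achievable with $m$ stored sums, for the worst set of $n$ points in $\R^d$. Put
\[
\gamma_2=1,\qquad \gamma_d=\lfloor 3d/2\rfloor-1\quad(d\ge3).
\]

\begin{theorem}\label{thm:lb}
For fixed $d\ge2$ and $\eps>0$, and all $m\ge n$, we have $m\,Q_d(n,m)=\Omega(n\log^{\gamma_d-\eps}n)$. This holds even for dominance queries.
\end{theorem}

\begin{theorem}\label{thm:ub}
For fixed $d\ge2$, we have $Q_d(n,n)\le\log^{\gamma_d}n\,(\log\log n)^{O(1)}$.
\end{theorem}

Hence the query bound with linear space is $(\log n)^{\gamma_d+o(1)}$. The exponents compare as follows.
\begin{center}
\begin{tabular}{l|ccccc}
$d$&2&3&4&5&6\\\hline
previous lower bound&1&2&3&4&5\\
this paper (both bounds)&1&3&5&6&8\\
previous upper bound&2&4&6&8&10
\end{tabular}
\end{center}

\paragraph{Challenges.}
Near the vertex of a dominance query, the points fall into about $\log^{d-1}n$ boxes of different shapes. The question is for how many shapes a single stored sum can be of use. For uniform points it can serve all of them, so a stronger lower bound needs a very different point set. Our points are polynomials. A stored sum acts as a received word, and a list-decoding argument shows that it serves only about $\log^{\lceil d/2\rceil-1}n$ shapes when $d\ge3$. The upper bound shows that this much sharing is always possible. In the plane, a separate argument based on planarity gains one more logarithm.

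\paragraph{Implications.}
Chazelle et al.~\cite{CEGHSS} proved that among $m$ boxes spanned by pairs of $n$ points, $\Omega(m^2/(n^2\log^{2d-2}(n^2/m)))$ have a common point. In the plane, Smorodinsky and Sharir~\cite{SS} gave examples in which only $O(m^2/(n^2\log(n^2/m)))$ do; see also~\cite{ARG}. Our proofs determine the worst-case exponent.

\begin{corollary}\label{cor:sel}
Take $m$ boxes, each having two of $n$ given points in general position as opposite vertices. Some point lies inside $\Omega(m^2/(n^2\log n))$ of them if $d=2$, and inside $\Omega(m^2/(n^2\log^{\gamma_d}n\log\log n))$ of them if $d\ge3$. The exponent $\gamma_d$ cannot be decreased.
\end{corollary}

\section{Preliminaries}

\paragraph{The model of computation.}
We use the model of~\cite{Chazelle,Afshani}. A data structure for $P$ is a family of subsets of $P$, called \emph{sums}. Singletons are free, and the \emph{storage} is the number of other sums. A query is answered by listing sums whose union is exactly the set of points in the query, and it costs the number of sums listed. The work of finding these sums is not counted.

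Such a cover gives the correct answer in every idempotent commutative semigroup. Conversely, a structure for any faithful semigroup, idempotent or not, yields such covers~\cite{Chazelle}. So Theorem~\ref{thm:lb} applies to all faithful semigroups.

\paragraph{Definitions and notation.}
Constants may depend on $d$, and $\tO$ hides a power of $\log\log n$. Vectors are compared coordinatewise, and their minima are taken coordinatewise. We write $a\gneq b$ if $a\ge b$ and $a\ne b$, and $a\prec b$ if $a_i<b_i$ for all $i$. The coordinate sum of $a$ is $|a|$, the $i$-th unit vector is $\one_i$, and $\one$ is the all-ones vector.

We use two published results.

\begin{theorem}[Brakensiek, Gopi and Makam~\cite{BGM}]\label{thm:bgm}
Let $p$ be prime and $k<N$. Consider the Reed--Solomon code of dimension $k$ over $\mathbb F_p(\alpha_1,\dots,\alpha_N)$ whose evaluation points are the indeterminates $\alpha_1,\dots,\alpha_N$. The Hamming distances from any word to any $r\ge2$ distinct codewords add up to more than $(r-1)(N-k)$.
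\end{theorem}

\begin{theorem}[Aronov, Ezra and Sharir~\cite{AES}; Ezra~\cite{Ezra}]\label{thm:net}
For every finite multiset in $\R^d$ and every $r\ge1$, some set of $O(r\log\log(r+4))$ points of $\R^d$ meets each box that contains at least a $1/r$ fraction of the multiset.
\end{theorem}

\section{The Lower Bound}\label{sec:lb}

This section proves Theorem~\ref{thm:lb}. For $d=2$ it follows from Chazelle's bound, so let $d\ge3$.

\subsection{Definitions and Setup}

Put $e=2^{d-1}$, and let $j\ge2$ be a constant that we choose at the end. Let $\Sigma$ be the set of $s\in\Z_{\ge0}^d$ with $|s|=j$. Given monic polynomials $g_{i,k}$ of degree $e$, for $1\le i\le d$ and $0\le k\le j$, put
\[
u_s=\prod_{i}\prod_{k<s_i}g_{i,k}\qquad(s\in\Sigma).
\]
Each $u_s$ is monic of degree $ej$.

\begin{lemma}\label{lem:code}
The $g_{i,k}$ can be chosen in $\Z[X]$ so that all their roots are distinct and the following hold.
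\begin{enumerate}
\item[(G1)] Put $k_0=ej+1$, and assign complex values to $N$ of the roots. If distinct polynomials $f_1,\dots,f_r$ of degree at most $ej$ take the assigned value at $N_1,\dots,N_r>k_0$ of these roots, then $\sum_\nu(N_\nu-k_0)\le N-k_0$.
\item[(G2)] Modulo every prime, the polynomials $u_s$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\mathbb F_p(\alpha)$, property (G1) is Theorem~\ref{thm:bgm}. We transfer it to characteristic zero. In a counterexample we may assume $r\le N$, so only finitely many patterns of agreement sets need to be excluded. The tuples $(f_\nu)$ that realize a pattern form the kernel of a matrix over $\Z[\alpha]$. Over an infinite field, this kernel has no tuple with distinct entries if and only if, for some $\mu\ne\nu$, appending the equations $f_\mu=f_\nu$ does not raise the rank. The ranks involved are the same over $\mathbb F_p(\alpha)$ for large $p$, over $\Q(\alpha)$, and at all complex points off a hypersurface.

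So (G1) and distinctness hold whenever a certain nonzero polynomial in the roots does not vanish. Multiplying it over all permutations of the roots gives a nonzero polynomial $\Phi$ in the coefficients of the $g_{i,k}$.

Let $h_1=X^2$ and $h_{i+1}=h_1\cdots h_i+1$, and let $G_i$ be the power of $h_i$ that has degree $e$. The $G_i$ are even, monic, and pairwise coprime modulo every prime. Take $g_{i,k}=G_i+M\theta_{i,k}$ with $\deg\theta_{i,k}<e$. For $s\ne s'$, the coefficient of $X^{ej-1}$ in $u_s-u_{s'}$ is $M\delta_{s,s'}$, where $\delta_{s,s'}$ is a nonzero linear form in $\theta$.

Choose an integral $\theta$ at which neither the $\delta_{s,s'}$ nor the top homogeneous part of $\Phi$ vanishes. Then let $M$ be a multiple of all $\delta_{s,s'}$ that is large enough to make $\Phi$ nonzero. If $u_s\equiv u_{s'}\pmod p$ with $s\ne s'$, then $p$ divides $M$. Hence $\prod G_i^{s_i}\equiv\prod G_i^{s'_i}\pmod p$, which contradicts unique factorization.
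\end{proof}

\paragraph{Tensor powers.}
Let $C$ be the space of rational polynomials of degree at most $ej$. For $0\le k\le j+1$, let $V_i(k)\subseteq C$ consist of the multiples of $g_{i,0}\cdots g_{i,k-1}$. Thus $V_i(0)=C$ and $V_i(j+1)=0$.

Let $C_t=C^{\otimes t}$, the polynomials in $X_1,\dots,X_t$ of degree at most $ej$ in each variable, and let $H_t=(j+1)^t$. We define decreasing chains of subspaces $V_i^t(r)\subseteq C_t$, for $0\le r\le H_t$, by $V_i^0(0)=\Q$, $V_i^0(1)=0$ and
\begin{equation}\label{eq:flag}
V_i^t(kH_{t-1}+r)=V_i(k+1)\otimes C_{t-1}+V_i(k)\otimes V_i^{t-1}(r)
\qquad(0\le k\le j,\ 0\le r\le H_{t-1}).
\end{equation}
In words, coordinate $i$ reads a polynomial as a string of $H_t$ digits. The digits are its remainders modulo $(g_{i,k_1}(X_1),\dots,g_{i,k_t}(X_t))$, in lexicographic order, and $V_i^t(r)$ says that the first $r$ digits vanish. For $t=1$ this is how digital nets are built~\cite{Nied}. Induction on $\ell$ gives
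\begin{equation}\label{eq:coarse}
V_i^t(rH_{t-\ell})=V_i^\ell(r)\otimes C_{t-\ell}.
\end{equation}

\paragraph{Shapes.}
A \emph{shape of level $t$} is a vector $\sigma=\sum_{\ell=1}^t s^\ell H_{t-\ell}$ with \emph{components} $s^1,\dots,s^t\in\Sigma$. All shapes of level $t$ have the same coordinate sum. Put $u_\sigma=u_{s^1}\otimes\dots\otimes u_{s^t}$. Then
\begin{equation}\label{eq:line}
\bigcap_iV_i^t(\sigma_i)=\Q u_\sigma,\qquad u_\sigma\notin V_i^t(\sigma_i+1),\qquad
\bigcap_iV_i^t(c_i)=0\ \text{ if }c\gneq\sigma .
\end{equation}
For $t=1$ this follows from coprimality. In general, an element of the first intersection has the form $u_{s^1}\otimes F$, and by \eqref{eq:flag} it lies in $V_i^t(s^1_iH_{t-1}+r)$ exactly when $F\in V_i^{t-1}(r)$. So induction applies.

\paragraph{Corners.}
Let $E$ be a finite-dimensional rational vector space. A \emph{corner over $(t,E)$} is a tuple $x=(x_1,\dots,x_d)$ of elements of $C_t\otimes E$. The \emph{agreement} of $F\in C_t\otimes E$ with $x$ is the vector $a(F)$ with
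\[
a_i(F)=\max\{r: F-x_i\in V_i^t(r)\otimes E\}.
\]
We say that $F$ \emph{reaches} the shape $\sigma$ if $a(F)\ge\sigma$, and \emph{exceeds} it if $a(F)\gneq\sigma$. It is \emph{tight} at $\sigma$ in coordinate $i$ if $a_i(F)=\sigma_i$. By \eqref{eq:line}, at most one $F$ has agreement at least $\sigma+\one_i$.

The \emph{list} of $x$ is the set of all $F$ that exceed some shape. A shape is a \emph{boundary shape} if some $F$ exceeds it and is tight at it in at least $\half$ coordinates. It is \emph{isolated} if some $F$ reaches it but none exceeds it.

\subsection{The Main Lemma}

Put $\rho=\lceil d/2\rceil-1\ge1$. Let $T=O(j\log^{d-1}j)$ be the bound in Lemma~\ref{lem:first} below, and put $B=\max\{T,(j+1)^\rho\}$.

\begin{lemma}[The Main Lemma]\label{lem:main}
Let $t\ge1$. For every $E$ and every corner over $(t,E)$:
\begin{enumerate}
\item[(i)] the list has at most $dT^t$ elements;
\item[(ii)] there are $O(tB^t)$ boundary shapes;
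\item[(iii)] there are $O(t^2B^t)$ isolated shapes.
\end{enumerate}
The constants depend only on $d$ and $j$.
\end{lemma}

A stored sum will give a corner, and these three quantities will bound the number of shapes for which the sum is of use. There are about $j^{(d-1)t}$ shapes in all, while $B^t$ is only about $j^{\rho t}$.

\subsection{Proof of the Main Lemma}

We remove one variable at a time. Organizing partial decodings in a tree is an idea from the list decoding of interleaved and tensor codes~\cite{GGR}. Here we need $d$ trees, and we must bound their overlay.

\begin{lemma}\label{lem:first}
Let $x$ be a corner over $(t,E)$ with $t\ge1$, and put $H=H_{t-1}$. To each $s\in\Sigma$ we can assign a vector $\tau^s\in\{0,\dots,H\}^d$ and a corner $y^s$ over $(t-1,C\otimes E)$, using at most $T=O(j\log^{d-1}j)$ distinct corners, with the following property. Write $a^s(F)$ for the agreement with $y^s$. Whenever $a(F)\ge sH$,
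\begin{enumerate}
\item[(a)] $\min(a(F)-sH,\,H\one)=\min(a^s(F),\tau^s)$, and
\item[(b)] $y_i^s-F\in u_s\otimes C_{t-1}\otimes E+C\otimes V_i^{t-1}(\tau_i^s)\otimes E$ for every $i$.
\end{enumerate}
The constant in $T$ depends only on $d$.
\end{lemma}

\begin{proof}
\emph{The trees.} Fix $i$. For $0\le r\le H$, let $D_r=(C_{t-1}/V_i^{t-1}(r))\otimes E$. Projecting all entries of $x$ to $C\otimes D_r$ gives a corner over $(1,D_r)$. The members of its list, that is, the elements whose agreement has coordinate sum above $j$, are the \emph{nodes of depth $r$}. The parent of a node is its projection to depth $r-1$. Projection can only increase agreement. Since $D_0=0$, there is a single root, with agreement $(j+1)\one$.

Give a node with agreement $c$ the weight $e|c|-ej-1\ge e-1$. The weights of the children of a node add up to at most its own weight. To see this, apply a linear functional on $D_r$ that keeps the children distinct, and use (G1) on the $e|c|$ roots of the $g_{l,k}$ with $k<c_l$. It follows that the tree has at most $2d(j+1)$ leaves. Split it into \emph{heavy paths} by continuing from each inner node to a heaviest child. Any other child has at most half the weight of its parent.

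\emph{The assignment.} The nodes with agreement at least $s+\one_i$ form a path from the root, because there is at most one at each depth. Let $\tau_i^s$ be the depth of the last of them, and let $\pi_i(s)$ be the heavy path that contains it. Let $y_i^s\in C\otimes C_{t-1}\otimes E$ be a fixed lift of the leaf at the end of $\pi_i(s)$. For $r\le\tau_i^s$, the projection of $y_i^s$ is then the node of depth $r$ with agreement at least $s+\one_i$.

Let $a(F)\ge sH$ and $r\le H$. By \eqref{eq:flag}, $a_i(F)\ge s_iH+r$ holds exactly when the projection of $F$ to depth $r$ has agreement at least $s+\one_i$. This happens exactly when $r\le\tau_i^s$ and $F$ has the same projection as $y_i^s$, which proves (a). At depth $\tau_i^s$, the projections of $F$ and $y_i^s$ both reach $s$, so (b) follows from \eqref{eq:line}.

\emph{The overlay.} It remains to count the tuples $(\pi_1(s),\dots,\pi_d(s))$. Let $\beta(\pi)$ be the agreement of the top node of $\pi$, so that $\beta(\pi_i(s))\ge s$. There are $O(j)$ choices for a member $\pi$ of the tuple that minimizes $|\beta(\pi)|$. Fix it, and put $\Delta=|\beta(\pi)|-j\ge1$.

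Every path $\pi'$ that occurs in such a tuple satisfies $\beta(\pi')\ge c$ for some integer vector $c\ge s$ with $|c|=j+\Delta$. This vector lies in the cube $\beta(\pi)+[-\Delta,\Delta]^d$. Consider two such paths in the same tree, with vectors $c$ and $c'$, whose top weights lie in the same interval $[2^k,2^{k+1})$. Neither top is an ancestor of the other. So there are two distinct nodes of equal depth with agreements at least $c$ and $c'$. By \eqref{eq:line} we get $|\min(c,c')|\le j$, and hence $\|c-c'\|_1\ge2\Delta$.

The cube contains only $O(1)$ vectors that are this far apart. There are $O(\log j)$ weight intervals, so each of the other $d-1$ members of the tuple has $O(\log j)$ choices.
\end{proof}

\paragraph{Proof of (i).}
We use induction. For $t=0$ the list consists of $x_1,\dots,x_d$. For $t\ge1$, suppose that $F$ exceeds $sH+\sigma'$, where $\sigma'$ has level $t-1$. Every coordinate of $\sigma'$ is below $H$, so (a) gives $a^s(F)\gneq\sigma'$. Thus $F$ is in the list of one of the $T$ corners $y^s$.

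\paragraph{Proof of (ii).}
Prescribing $\half$ coordinates of a shape leaves at most $(j+1)^\rho$ choices for each component.

For $\ell\le t$, view $x$ as a corner over $(\ell,C_{t-\ell}\otimes E)$. By \eqref{eq:coarse}, the agreement of $F$ becomes $\lfloor a(F)/H_{t-\ell}\rfloor$. For $F$ in the list of $x$, let $\ell$ be least such that $F$ is in the list in this view. By (i), at most $dT^\ell$ elements have a given $\ell$. If $\ell\ge1$, then all shapes reached by $F$ have the same first $\ell-1$ components. Indeed, these components form a shape that $F$ reaches but does not exceed in the view of level $\ell-1$. So the number of boundary shapes is at most
\[
\sum_{\ell=0}^t dT^\ell\cdot2^d(j+1)^{\rho(t-\ell+1)}\le (t+1)d2^dB^{t+1}=:W_t .
\]

\paragraph{Proof of (iii).}
Let $Z_t$ be the largest possible number of isolated shapes, so $Z_0\le1$. Let $sH+\sigma'$ be isolated and reached by $F$. By (a), $\sigma'\le\tau^s$ and $F$ reaches $\sigma'$ for the corner $y^s$. Put $J=\{i:\tau_i^s>\sigma'_i\}$.

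If $|J|\le d/2$, then at least $\half$ coordinates of $\sigma'$ are prescribed by $\tau^s$. There are at most $|\Sigma|2^dB^{t-1}$ such pairs $(s,\sigma')$. For the remaining pairs we have $|J|>d/2$, and we prove two claims.

\emph{First, $\sigma'$ is an isolated or boundary shape of $y^s$.} Otherwise some $G$ exceeds $\sigma'$ for $y^s$ and is not tight in some coordinate of $J$. Then $c=\min(a^s(G),\tau^s)\gneq\sigma'$. By (b), the image of $G-F$ in $(C/\Q u_s)\otimes C_{t-1}\otimes E$ lies in $(C/\Q u_s)\otimes V_i^{t-1}(c_i)\otimes E$ for every $i$. By \eqref{eq:line} this image is zero, so $a(G)\ge sH$. Now (a) shows that $G$ exceeds $sH+\sigma'$, a contradiction.

\emph{Second, $(y^s,\sigma')$ determines $s$.} Suppose that $s'\ne s$ gives the same corner $y$ and the same $\sigma'$, and let $F'$ reach $s'H+\sigma'$. The two sets $J$ intersect, so $c=\min(\tau^s,\tau^{s'})\gneq\sigma'$. By (b), for each $i$ there are $z_i$ and $z'_i$ with
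\[
y_i\equiv F+u_s\otimes z_i\equiv F'+u_{s'}\otimes z'_i\pmod{C\otimes V_i^{t-1}(c_i)\otimes E}.
\]
Apply to the first factor a functional $\phi$ with $\phi(u_s)=1$ and $\phi(u_{s'})=0$. This gives $z_i\equiv z$ for the single element $z=\phi(F'-F)$. Hence $G=F+u_s\otimes z$ satisfies $a(G)\ge sH$ and $a^s(G)\ge c$. By (a) it exceeds $sH+\sigma'$, again a contradiction.

Therefore $Z_t\le|\Sigma|2^dB^{t-1}+T(Z_{t-1}+W_{t-1})$, which gives $Z_t=O(t^2B^t)$. \qed

\subsection{The Lower Bound Proof}

Let $\Psi=O(t^2B^t)$ be the sum of the three bounds in Lemma~\ref{lem:main}. Take $E=\Q^2$ and positive integers $K\mid b$. For $z\in E$, put
\[
\chi_i(z)=z_1+z_2\quad(i\le\half),\qquad \chi_i(z)=bz_2-z_1\quad(i>\half).
\]
The two forms add up to $(b+1)z_2$. On each of the vectors $v=(c,1)$ with $c\in\{0,\dots,b-1\}$, both take values in $[1,b]$.

\paragraph{The orders.}
For each $i$, choose a basis $\psi_1,\psi_2,\dots$ of the dual of $C_t$ such that every $V_i^t(r)$ is the common kernel of an initial segment. Order $C_t\otimes E$ lexicographically by
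\[
\chi_i(\psi_1F),\ (\psi_1F)_2,\ \chi_i(\psi_2F),\ (\psi_2F)_2,\ \dots
\]
This total order $\le_i$ is invariant under translation. It also satisfies:
\begin{itemize}
\item[(O1)] If $F\notin V_i^t(r)\otimes E$ and $F'\in V_i^t(r)\otimes E$, then $F+F'$ has the same sign as $F$. In particular, each $V_i^t(r)\otimes E$ is convex for $\le_i$.
\end{itemize}
If $\chi_i(z)\ne0$, the sign of $u_\sigma\otimes z$ is that of $\chi_i(z)$, times a sign that depends only on $i$ and $\sigma$. Keep the shapes with the most frequent sign vector, and reverse orders as needed. This leaves $L\ge2^{-d}|\Sigma|^t$ \emph{active} shapes, and:
\begin{itemize}
\item[(O2)] If $\sigma$ is active and $\chi_i(z)>0$, then $u_\sigma\otimes z>_i0$.
\end{itemize}

\paragraph{The points and the queries.}
Let $U$ be an integer bounding the coefficients of the $u_s$ in absolute value. Put $D=2(ej+1)^t$ and $M=4DbU^t$. Let $\Lambda$ be the set of the $N=M^D$ elements of $C_t\otimes E$ with all coefficients in $\{0,\dots,M-1\}$. Embed $\Lambda$ in $\R^d$ by its ranks in the $d$ orders.

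The point set $P$ consists of the $N/K$ elements whose first component has its coefficient of $(X_1\cdots X_t)^{ej}$ divisible by $K$. The \emph{queries} are the $q\in\Lambda$ such that $q-u_\sigma\otimes v\in\Lambda$ for all active $\sigma$ and all $v$ as above. There are at least $N/2$ of them.

Call $q-u_\sigma\otimes v$ a \emph{target} of $q$ of shape $\sigma$ if it lies in $P$. Since $u_\sigma$ is monic, $q$ has exactly $b/K$ targets of each active shape. All $Lb/K$ targets are distinct, and $q$ dominates them by (O2).

The \emph{saving} of a nonempty sum $A\subseteq P$ is
\[
\sum_q\max\{0,\ (\text{number of targets of $q$ in $A$})-1\},
\]
where $q$ ranges over the queries that dominate all of $A$.

\begin{lemma}\label{lem:save}
Every sum has saving at most $(b/K)(dL+9b\Psi)$. If $b=K$, the second term can be omitted.
\end{lemma}

\begin{proof}
Let $x_i$ be the largest element of $A$ under $\le_i$, and consider the corner $x$. Suppose that $q$ dominates $A$ and has a target $p\in A$ of shape $\sigma$. Then $p\le_ix_i\le_iq$ for all $i$, so $q$ reaches $\sigma$ by (O1). Call $(q,\sigma)$ a \emph{hit}.

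For each $\sigma$, at most $d$ elements exceed $\sigma$. So the hits in which $q$ exceeds $\sigma$ contribute at most $dLb/K$.

In any other hit we have $a(q)=\sigma$, and $q$ reaches no other shape. Then $q$ contributes only if $A$ contains two of its targets of shape $\sigma$, which is impossible if $b=K$. Call $\sigma$ \emph{useful} if this happens for some $q$.

Each shape has at most $9b$ hits. Indeed, if $(q,\sigma)$ and $(q',\sigma)$ are hits, then $q'-q=u_\sigma\otimes z$ by \eqref{eq:line}, and $z$ is integral because $u_\sigma$ is monic. Each of the two queries dominates a target of shape $\sigma$ of the other, so (O2) gives $|\chi_i(z)|\le b$ for all $i$. This leaves at most $3$ values of $z_2$, and at most $2b+1$ values of $z_1$ for each.

It remains to show that there are at most $\Psi$ useful shapes. Let $\sigma$ be useful, with query $q$ and targets $q-u_\sigma\otimes v$ and $q-u_\sigma\otimes v'$. Suppose that it is neither isolated nor a boundary shape. Then some $F$ exceeds $\sigma$ and is tight in fewer than $\half$ coordinates. By \eqref{eq:line}, $F=q-u_\sigma\otimes z$ for some $z\in\Q^2$.

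In a coordinate $i$ that is not tight, $x_i-F\in V_i^t(\sigma_i+1)\otimes E$. As $x_i$ lies between both targets and $q$, properties (O1) and (O2) give
\[
0\le\chi_i(z)\le\min\{\chi_i(v),\chi_i(v')\}.
\]
There is such a coordinate for each of the two forms. Adding the inequalities yields $0\le z_2\le1$. If $z_2=0$, then $z=0$ and $F=q$, although $q$ does not exceed $\sigma$. If $z_2=1$, then $z=v=v'$. Hence $0<z_2<1$.

The second component of $F$ equals $-z_2u_\sigma$ modulo integer polynomials, so its leading coefficient determines $z_2$. If the same $F$ arises for another shape $\sigma'$, then $u_\sigma\equiv u_{\sigma'}$ modulo a prime that divides the denominator of $z_2$. The factors of these products are monic, so they are congruent one by one, and (G2) gives $\sigma=\sigma'$. Thus each member of the list accounts for at most one shape, and Lemma~\ref{lem:main} completes the proof.
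\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
We have $|\Sigma|\ge j^{d-1}/(d-1)!$ and $B=O(j^\rho\log^{d-1}j)$, and $2d-2-\rho=\gamma_d$. So we can fix $j$ with $|\Sigma|^2/B\ge(ej+1)^{\gamma_d-\eps/2}$. We may assume that $n$ is large and that $m\le n\log^{\gamma_d}n$. Let $t$ be largest with $(ej+1)^t\le\log n/(\log\log n)^2$. Then
\[
L^2/\Psi=\Omega(\log^{\gamma_d-\eps}n).
\]
Put $K=\lceil8(d+18)m/n\rceil$ and $b=K\lceil L/(\Psi K)\rceil$. Either $b=K$ or $b\le2L/\Psi$, so every saving is at most $(d+18)Lb/K$. Also $M=\log^{O(1)}n$, and hence $\log N=D\log M=o(\log n)$.

Place $\lfloor nK/N\rfloor$ copies of the construction along a line that increases in the first coordinate and decreases in the second, so that each query dominates points of its own copy only. Add points that no query dominates to make $n$ points in all. Some copy contains at most $2mN/(nK)\le N/(4(d+18))$ of the stored sums. Their total saving is at most $NLb/(4K)$.

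A query costs at least its number of targets, minus its contributions to the savings of the sums it uses. Averaging over at least $N/2$ queries, some query costs at least
\[
\frac{Lb}{K}-\frac{Lb}{2K}\ge\frac{L^2}{2\Psi K}=\Omega\Bigl(\frac nm\log^{\gamma_d-\eps}n\Bigr).\qedhere
\]
\end{proof}

\section{The Upper Bounds}\label{sec:ub}

\paragraph{A rough sketch.}
We first show that, for any distribution of queries, some corner lies between many points and the queries that dominate them. We then use duality and weak nets, in the manner of Alon and Kleitman~\cite{AK}, to find few corners that cover all but a few points of \emph{every} query. Treating these corners as a new and smaller point set, we repeat. Finally we reduce boxes to dominance queries.

Consider a grid $G=\prod_i\{0,\dots,2^{L_i}-1\}$. Assume that $L_1$ is the largest of the $L_i\ge1$, and put $\Pi=\prod_iL_i$.

A \emph{weighted graph} on $G$ consists of a finite set $X$ of points and a finite set $Y$ of queries, with probability weights $\alpha$ and $\beta$, and a set of edges. Every vertex has a position in $G$, and positions may coincide. Every edge $(a,q)\in X\times Y$ satisfies $a\prec q$ and has weight $\alpha(a)\beta(q)$. A grid point $p$ \emph{pierces} the edge if $a\le p\prec q$.

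We call $\Gamma$ a \emph{selection bound} for $G$ if, in every weighted graph of total edge weight $\eps$, some $p$ pierces edges of weight at least $\eps^2/\Gamma$.

\subsection{Two Selection Lemmas}

The first lemma uses the fact that, of any two points, one is at least as large as the other in half of the coordinates. This observation also underlies~\cite{BL,ABKKW}.

\begin{lemma}\label{lem:seld}
For $d\ge2$, the grid has a selection bound $O(L_1^{\half-1}\,\Pi\log(2\Pi))$.
\end{lemma}

\begin{proof}
For an edge $(a,q)$, let $J_i\ni a_i$ and $J'_i\ni q_i$ be the halves of the smallest dyadic interval that contains $a_i$ and $q_i$. Call $(J_1,\dots,J_d)$ the \emph{cell} of the edge. The point $(\max J_i)_i$ pierces all edges of the cell.

The \emph{column} of the cell consists of the points with coordinate $i$ in $J_i$ for all $i\ge2$, and of the queries with coordinate $i$ in $J'_i$ for all $i\ge2$. Let $\omega(J)$ be the weight of the vertices of the column whose first coordinate lies in $J$. The \emph{mass} of the cell is $\omega(J_1\cup J'_1)$.

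Each vertex contributes to the mass of at most $\Pi$ cells, so at most $2/\eps$ cells have mass at least $\eps\Pi$. If these carry edge weight $\eps/4$ or more, then one of them carries at least $\eps^2/8$ and we are done. Each query has edges in at most $\Pi$ cells, so the cells of mass at most $\eps/(4\Pi)$ carry edge weight at most $\eps/4$. Discard both kinds of cells.

Reflecting the grid exchanges the roles of points and queries; a piercing point is carried back to one after a shift by $\one$. So we may assume that the remaining cells with $\omega(J'_1)\le\omega(J_1)$ carry weight at least $\eps/4$, and we keep only these.

Fix a query $q$ and the lengths of $J_2,\dots,J_d$. This fixes the column. The intervals $J_1\cup J'_1$ of the kept cells at $q$ are nested, and the mass at least halves from each to the next. All masses are within a factor $4\Pi^2$ of each other. Hence $q$ has edges in at most $R=O((\Pi/L_1)\log(2\Pi))$ kept cells. Let $A(q,c)$ be the set of its neighbors in the kept cell $c$. By the Cauchy--Schwarz inequality,
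\[
\sum_q\beta(q)\sum_c\alpha(A(q,c))^2\ge\frac{\eps^2}{16R}.
\]

A \emph{rounding} of a point is obtained by raising at most $\half$ of its coordinates, each to the right end of a proper dyadic interval containing it. A point has at most $\kappa=2^dL_1^{\half}$ roundings. Of any two members of $A(q,c)$, one, say $a$, is smaller than the other, $a'$, in at most $\half$ coordinates. Raising these coordinates to $\max J_i$ gives a rounding of $a$ that pierces $(a',q)$.

Draw $a$ from $\alpha$ and take a uniformly random rounding of it. The expected pierced weight is at least $\frac1{2\kappa}\sum_q\beta(q)\sum_c\alpha(A(q,c))^2\ge\eps^2/(32\kappa R)$.
\end{proof}

The second lemma combines the crossing order on rectangles~\cite{AG} with sampling and planarity, which Smorodinsky and Sharir~\cite{SS} used for other selection theorems.

\begin{lemma}\label{lem:sel2}
For $d=2$, the grid has a selection bound $O(L_1+L_2)$.
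\end{lemma}

\begin{proof}
Put $h=L_1+L_2$, let $\eps>0$, and let $\delta$ be the largest weight pierced by one point. Suppose that $\delta<\eps^2/(c_0h)$ for a large constant $c_0$. Put $N=\lfloor\eps/(200\delta)\rfloor$, so that $N\eps\ge32h$.

Sample $N$ points and $N$ queries independently, treating repetitions as distinct vertices. Move each point slightly up and right, and each query slightly down and left, into general position. Draw each edge between sampled vertices as the diagonal of a rectangle. If a real point $z$ lies in this rectangle, then $\lfloor z\rfloor$ pierces the edge.

Call an edge \emph{empty} if its rectangle contains no third vertex. The expected number of edges is $N^2\eps$. The expected number of nonempty ones is at most $2N^3\delta\le N^2\eps/2$.

Order the empty edges by \emph{crossing}: one precedes another if its horizontal interval strictly contains that of the other at both ends, and its vertical interval is strictly contained in that of the other at both ends. The edges of a chain have distinct endpoints, and their rectangles have a common point.

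An antichain is a plane graph. Indeed, suppose that empty edges $(a,q)$ and $(a',q')$ with distinct endpoints meet. By emptiness, $a$ and $a'$ are incomparable, and so are $q$ and $q'$. If $a$ is to the left of and above $a'$, then the first edge has the smaller slope, so $q$ is to the right of and below $q'$. Hence the rectangles cross.

A plane bipartite graph on $2N$ vertices has at most $4N$ edges. The empty edges split into $\ell$ antichains, where $\ell$ is the length of a longest chain. Therefore $\mathbb E\,\ell\ge N\eps/8$.

On the other hand, a fixed grid point pierces $k$ sampled edges with distinct endpoints with probability at most $(N^2\delta)^k/k!\le(3N^2\delta/k)^k$. For $k\ge N\eps/16$ this is at most $4^{-k}$. There are $2^h$ grid points, so $\mathbb E\,\ell\le N\eps/16+1<N\eps/8$, a contradiction.
\end{proof}

\subsection{Dominance Queries}

\begin{lemma}\label{lem:dom}
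Let $X$ be a multiset of at most $n$ points in $G$, where $L_1=O(\log n)$. Let $\Gamma\ge\Pi/L_1$ be a selection bound, and let $\lambda\ge1$. Then $O(|X|/\lambda)$ sums answer every query $\{a\in X:a\prec q\}$, $q\in G$, at cost $\tO(\lambda\Gamma)$.
\end{lemma}

\begin{proof}
We first find $S\subseteq G$ with $|S|\le|X|/\lambda$ and the following property:
\begin{equation}\label{eq:sparse}
\text{for every $q$, all but $\tO(\lambda\Gamma)$ points $a\prec q$ of $X$ have some $p\in S$ with $a\le p\prec q$.}
\end{equation}
Put $M=\lfloor|X|/(c_1\lambda\log\log(n+4))\rfloor$ for a large constant $c_1$. If $M=0$, take $S=\emptyset$.

Otherwise consider a zero-sum game. One player picks $p\in G$. The other picks $q\in G$ and a set $A\subseteq X$ of points $a\prec q$, and receives
\[
|A|-M\cdot|\{a\in A:a\le p\prec q\}|.
\]
A mixed strategy of the second player defines a weighted graph, with uniform $\alpha$ and with one query vertex for each pair $(q,A)$. If its edge weight is $\eps$, then some $p$ holds the expected payoff to $|X|(\eps-M\eps^2/\Gamma)\le|X|\Gamma/(4M)$. We may round $\Gamma$ up to an integer. By the minimax theorem, there is a rational distribution $\nu$ on $G$ such that, for all $q$,
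\[
\sum_{a\prec q}\max\bigl\{0,\ 1-M\,\nu\{p:a\le p\prec q\}\bigr\}\le\frac{|X|\Gamma}{4M}.
\]
So for each $q$, all but $|X|\Gamma/(2M)=\tO(\lambda\Gamma)$ of these boxes have measure at least $1/(2M)$. Apply Theorem~\ref{thm:net} to $\nu$ with $r=2M$, and round the resulting points down to the grid. This gives $S$.

Now let $X_0=X$ and $X_1=S$. Obtain $X_{k+1}$ from $X_k$ by \eqref{eq:sparse} with $\lambda=2$, and stop at the first $X_r$, $r\ge1$, of size at most $|X|/(\lambda\Pi)$. Then $r=O(\log(2\Pi))$. For every $p\in X_1\cup\dots\cup X_r$, store the sum $\{a\in X:a\le p\}$. For every $p\in X_r$, also store the sums of the at most $\Pi/L_1$ points obtained by raising each of $p_2,\dots,p_d$ to the right end of a proper dyadic interval containing it. The storage is $O(|X|/\lambda)$.

To answer $q$, use the exceptional points of $X_0$ in \eqref{eq:sparse} as singletons, and use the sums of the exceptional points of $X_1,\dots,X_{r-1}$. Every point still uncovered is dominated by some $p\in X_r$ with $p\prec q$. Group these $p$ by the intervals $J_2,\dots,J_d$ of the pair $(p,q)$, as in Lemma~\ref{lem:seld}. There are at most $\Pi/L_1$ groups. In each group, the raised sum of the member with the largest first coordinate lies in the query and covers the sums of the whole group.
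\end{proof}

\subsection{Boxes}

\begin{lemma}\label{lem:box}
For $d\ge2$, $\lambda\ge1$ and any $n$ points in $\R^d$, storage $O(n/\lambda)$ suffices to answer every box at cost $\tO(\lambda\log^{\lfloor3d/2\rfloor-1}n)$.
\end{lemma}

\begin{proof}
Replace the coordinates by their ranks, written with $h=O(\log n)$ bits, where $h\ge2$ is a power of two. A \emph{block of length $L$} is a set of bit positions $\{k+1,\dots,k+L\}$, where $L$ is a power of two that divides $k$.

Split an interval $(y,z)$ at the first bit where $y$ and $z$ differ. The right part consists of the numbers below $z$ that share a certain prefix with $z$. Partition the bit positions after this prefix into $O(\log h)$ blocks. Then the right part is a union of $O(\log h)$ sets, each of the form: agree with $z$ before a given block, and be smaller than $z$ inside it. The left part is symmetric.

A box is therefore a union of $O(\log^dh)$ dominance queries, each in one \emph{subproblem}. A subproblem specifies, for every coordinate, a block, a prefix before the block, and an orientation. It contains the points that have these prefixes, and it maps them to a grid by their bits inside the blocks.

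For given block lengths $L_1,\dots,L_d$, each point belongs to $2^dh^d/\Pi$ subproblems. Apply Lemmas~\ref{lem:seld} and~\ref{lem:dom} to each of them, with parameter $\lambda(h^d/\Pi)\log^dh$. There are $O(\log^dh)$ choices of lengths, so the total storage is $O(n/\lambda)$. Each dominance query costs
\[
\tO\bigl(\lambda\,(h^d/\Pi)\cdot h^{\half-1}\Pi\bigr)=\tO(\lambda h^{\lfloor3d/2\rfloor-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
For $d\ge3$, use Lemma~\ref{lem:box} with $\lambda$ a large constant.

For $d=2$, we use the grid recursion of Alstrup, Brodal and Rauhe~\cite{ABR} in rank space. Let $h=\lceil\log_2n\rceil\ge4$. A node with $n'$ points is a leaf if $n'\le h^6$. Otherwise put $g=\lceil\sqrt{n'}/h^2\rceil$, and split its points evenly into $g$ rows and also into $g$ columns. These $2g$ sets are its children, and each has at most $2h^2\sqrt{n'}$ points.

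By induction, a node of depth $i$ has $n'\le4h^4n^{1/2^i}$ points. It follows that $2^i\le h$ and $2^i\log n'=\tO(h)$. The nodes of depth $i$ contain at most $2^in$ points in total. Put $\lambda_i=\lambda2^i\log h$, where $\lambda$ is a large constant. We store the following at depth $i$.
\begin{itemize}
\item Each leaf has the structure of Lemma~\ref{lem:box} with parameter $\lambda_i$. A query in it costs $\tO(\lambda_i)=\tO(h)$.
\item Each inner node has dominance structures for all four orientations in its own rank space, from Lemmas~\ref{lem:sel2} and~\ref{lem:dom} with parameter $\lambda_i$. A query in them costs $\tO(\lambda_i\log n')=\tO(h)$.
\item Each inner node stores all rectangles of its $g\times g$ grid whose side lengths are powers of two. These are $O(n'/h^2)$ sums, and any grid rectangle is a union of four of them.
\end{itemize}
The total storage is $O(n/\lambda+n/h)$, which is at most $n$ for large $\lambda$ and $n$.

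Consider a query at an inner node. If it has no two opposite sides, it is a dominance query. If two opposite sides lie in the same row or column, pass it to that child. Otherwise cover the full grid cells inside it with four sums, and pass it to the row or column that contains each of its sides. In that child, the opposite side disappears.

A four-sided query thus splits once, into four queries with at most three sides. A three-sided query splits into two dominance queries and one query with at most three sides. So $O(1)$ nodes are visited at each of the $O(\log h)$ depths, and the total cost is $\tO(\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sel}]
Pass to rank space. After reflections, $\Omega(m)$ of the boxes are spanned by pairs $a\prec q$. Apply Lemma~\ref{lem:sel2} or~\ref{lem:seld} with uniform weights and all $L_i=O(\log n)$. The point $p+\one/2$ lies inside all boxes that $p$ pierces.

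For $d=2$, optimality is shown in~\cite{SS}. For $d\ge3$, use the construction of Section~\ref{sec:lb} with $K=1$, $b=\lceil L/\Psi\rceil$ and $t\to\infty$. Its $N$ points span $m\ge NbL/2$ boxes between queries and their targets. Given a point of $\R^d$, let $A$ be the set of points that it dominates. By the counts in Lemma~\ref{lem:save}, the given point lies in at most $dbL+9bL+9b^2\Psi=O(bL)$ of the boxes. This is $O(m^2/(N^2bL))$. Since $\log N=O(t(ej+1)^t)$, we have $bL=\Omega(\log^{\gamma_d-\eps}N)$.
\end{proof}

\section{Conclusions}

We have shown that idempotent orthogonal range searching with linear space has query bound $(\log n)^{1+o(1)}$ in the plane and $(\log n)^{\lfloor3d/2\rfloor-1+o(1)}$ for $d\ge3$. Overlapping sums therefore beat range trees on every point set, and uniform point sets are not the hardest once $d\ge3$.

We leave two questions. (i) What are the lower-order factors? In the plane only a power of $\log\log n$ separates Theorem~\ref{thm:ub} from Afshani's bound. (ii) Our upper bounds count stored sums and semigroup operations only. Can the sums also be located within the same space and time on a RAM?

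\begin{thebibliography}{99}\small
\bibitem{Afshani} P. Afshani. A new lower bound for semigroup orthogonal range searching. SoCG 2019. arXiv:1903.07967.
\bibitem{ABKKW} N. Alon, G. Brightwell, H. A. Kierstead, A. V. Kostochka and P. Winkler. Dominating sets in $k$-majority tournaments. \emph{J. Combin. Theory Ser. B} 96, 2006.
\bibitem{AK} N. Alon and D. J. Kleitman. Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem. \emph{Adv. Math.} 96, 1992.
\bibitem{ABR} S. Alstrup, G. S. Brodal and T. Rauhe. New data structures for orthogonal range searching. FOCS 2000.
\bibitem{AES} B. Aronov, E. Ezra and M. Sharir. Small-size $\eps$-nets for axis-parallel rectangles and boxes. \emph{SIAM J. Comput.} 39, 2010.
\bibitem{AMM} S. Arya, T. Malamatos and D. M. Mount. On the importance of idempotence. STOC 2006.
\bibitem{ARG} P. Ashok, N. Rajgopal and S. Govindarajan. Selection lemmas for various geometric objects. arXiv:1401.0443.
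\bibitem{AG} E. Asplund and B. Gr\"unbaum. On a coloring problem. \emph{Math. Scand.} 8, 1960.
\bibitem{BL} I. B\'ar\'any and J. Lehel. Covering with Euclidean boxes. \emph{European J. Combin.} 8, 1987.
\bibitem{Bentley} J. L. Bentley. Multidimensional divide-and-conquer. \emph{Commun. ACM} 23, 1980.
\bibitem{BGM} J. Brakensiek, S. Gopi and V. Makam. Generic Reed--Solomon codes achieve list-decoding capacity. STOC 2023. arXiv:2206.05256.
\bibitem{Chazelle} B. Chazelle. Lower bounds for orthogonal range searching: II. The arithmetic model. \emph{J. ACM} 37, 1990.
\bibitem{CEGHSS} B. Chazelle, H. Edelsbrunner, L. J. Guibas, J. E. Hershberger, R. Seidel and M. Sharir. Selecting heavily covered points. \emph{SIAM J. Comput.} 23, 1994.
\bibitem{Ezra} E. Ezra. A note about weak $\eps$-nets for axis-parallel boxes in $d$-space. \emph{Inform. Process. Lett.} 110, 2010.
\bibitem{GGR} P. Gopalan, V. Guruswami and P. Raghavendra. List decoding tensor products and interleaved codes. \emph{SIAM J. Comput.} 40, 2011.
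\bibitem{Nied} H. Niederreiter. Low-discrepancy and low-dispersion sequences. \emph{J. Number Theory} 30, 1988.
\bibitem{SS} S. Smorodinsky and M. Sharir. Selecting points that are heavily covered by pseudo-circles, spheres or rectangles. \emph{Combin. Probab. Comput.} 13, 2004.
\bibitem{Yao} A. C. Yao. Space-time tradeoff for answering range queries. STOC 1982.
\end{thebibliography}

\end{document}
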